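\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Main}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\title{Surface subgroups and lattices with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible lattice in a centre-free semisimple Lie
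group without compact factors either is virtually free or contains a
Zariski dense Anosov subgroup isomorphic to the fundamental group of a
closed surface of genus at least two. There is no restriction on the
type of the Lie group or on the cusps of the lattice. The subgroups
are small perturbations of finite-index subgroups of a surface group
chosen in advance in the Lie group.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the surface subgroup problem for locally symmetric
spaces of finite volume. Throughout, $G$ is a non-trivial connected
semisimple Lie group with trivial centre and no compact factors,
$\Gamma$ is a lattice in $G$, and $X=\Gamma\backslash G$. We call
$\Gamma$ \textsl{cusped} if $X$ is not compact. We regard $G$ as the
identity component of the real algebraic group $\mathrm{Aut}(\fg)$.

The letter $H$ denotes the fundamental group of a closed orientable
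surface $\Sigma$ of genus at least two, and a \textsl{surface
subgroup} is a subgroup isomorphic to such an $H$. The word
\textsl{Anosov} always refers to a minimal parabolic subgroup. In rank
one it means convex cocompact.

For hyperbolic 3--manifolds, Cooper--Long--Reid~\cite{CLR} found
surface subgroups in the presence of boundary, and Easson~\cite{Easson}
showed that they survive a large class of handlebody attachments.
Kahn--Markovi\'c~\cite{KM} settled the closed case. Quasi-Fuchsian
surfaces in cusped 3--manifolds were constructed by
Masters--Zhang~\cite{MZ}, Cooper--Futer~\cite{CF} and
Kahn--Wright~\cite{KW}.

For cocompact lattices, the method of~\cite{KM} has been extended to
rank one by Hamenst\"adt~\cite{Ham} and Kahn--Rao~\cite{KR}, and to
groups satisfying a flip assumption by
Kahn--Labourie--Mozes~\cite{KLM}. The recent preprint~\cite{Gen2}
treats $\PSL_n(\R)$ for $n>3$ and leaves $n=3$ as a question. For
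cusped lattices outside dimension three, Zariski dense surface
subgroups have come from arithmetic constructions in particular
families: see Long--Reid--Thistlethwaite~\cite{LRT},
Audibert~\cite{Aud}, Douba~\cite{Douba} and
Edelman-Mu\~noz--Zshornack~\cite{EMZ}. We solve the problem for every
lattice.

\begin{Main}[Theorems~\ref{thm:compact} and~\ref{thm:general}]
\label{main:subgroup}
Let $\Gamma$ be an irreducible lattice in $G$ which is not a cusped
lattice in $\PSL_2(\R)$. Then $\Gamma$ contains a surface subgroup
which is Anosov and Zariski dense in $G$.
\end{Main}

The excluded lattices are virtually free, so they have no surface
subgroups. The theorem applies, for example, to the Hilbert modular
groups, to $\SL_n(\mathcal{O}_k)$ for $n\geq3$ and every number field
$k$, to lattices in indefinite orthogonal and unitary groups, and to
non-arithmetic lattices with cusps. Reducible lattices are dealt with
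in Corollary~\ref{cor:reducible}.

We deduce Theorem~\ref{main:subgroup} from a result which prescribes
the shape of the surface. Roughly, a representation $\rho\colon H\to
G$ is \textsl{approximable in $\Gamma$} if arbitrarily small
perturbations of $\rho$ carry finite-index subgroups of $H$ into
$\Gamma$; see Definition~\ref{def:approx}. Bowen~\cite{Bowen}
introduced these perturbations. He proved approximability for free
groups in cocompact lattices and for convex cocompact free groups in
lattices of $\SO(n,1)$, and he raised the question for surface groups.
Rao~\cite{Rao} obtained a result of this kind for quasi-Fuchsian
groups of genus two and cocompact Kleinian groups.

\begin{Main}[Theorems~\ref{thm:compact} and~\ref{thm:approx}]
\label{main:approx}
A Zariski dense Anosov representation $\rho\colon H\to G$ is
approximable in $\Gamma$ in each of the following situations.
\begin{enumerate}
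\item $\Gamma$ is cocompact.
\item $\Gamma$ is irreducible, every simple factor of $G$ has rank
one, and $G\neq\PSL_2(\R)$.
\item $\Gamma$ is irreducible, and $\rho$ is sparse in some simple
factor of rank at least two.
\end{enumerate}
\end{Main}

Sparseness is the convergence of a Poincar\'e series
(Definition~\ref{def:sparse}). Sparse representations always exist,
which is all that Theorem~\ref{main:subgroup} needs. We do not know
whether this hypothesis can be removed from
Theorem~\ref{main:approx}.

The proof has three ingredients. The first is combinatorial. Gluing
polygons according to a solution of linear matching equations gives
only a branched cover of $\Sigma$. In Section~\ref{sec:branch} we show
how to move the branch points onto a family of closed curves with
periodic labels, and then remove them.

The second ingredient is a solution of the matching equations in which
such curves occur. We let the image $g$ of one generator vary in an
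open subset of $G$, keeping its two neighbours in the relator fixed.
The freedom in $g$ produces the closed curves, and the fixed
neighbours ensure that the other equations are undisturbed. This
occupies Sections~\ref{sec:periodic} and~\ref{sec:balance}. The
division of $X$ into cells, the matching equations, and the convexity
argument which absorbs finite excursions into the cusps are adapted
from Bowen's work on free groups~\cite{Bowen}.

These two ingredients suffice in the non-cusped case
(Section~\ref{sec:compact}). The third, in Section~\ref{sec:general},
is a proof that a typical $H$--orbit meets the cusps in finite
clusters. In higher rank the horoballs overlap, so that a cluster
might pass through infinitely many of them. We use planarity to show
that an infinite cluster forces a whole geodesic ray to stay in the
cusps, and decay of matrix coefficients to exclude such rays.

\section{Choosing the representations $\rho_g$}
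\label{sec:reps}

Fix a left-invariant Riemannian metric on $G$. Normalize Haar measure
$\vol$ so that it induces a probability measure $\mu$ on $X$. Let $S$
be a finite generating set of $H$, with word length $|h|$.

\begin{Def}
\label{def:approx}
A map $f\colon H\to G$ is an \textsl{$\ep$--perturbation} of $\rho$ if
\[ \dist\bigl(f(hs),f(h)\rho(s)\bigr)<\ep \qquad (h\in H,\ s\in S).\]
It is \textsl{$\Gamma$--periodic}, with \textsl{holonomy} $\theta$, if
$\theta\colon H'\to\Gamma$ is a homomorphism on a finite-index
subgroup and $f(h'h)=\theta(h')f(h)$ for $h'\in H'$, $h\in H$. We call
$\rho$ \textsl{approximable in $\Gamma$} if it has a
$\Gamma$--periodic $\ep$--perturbation for every $\ep>0$.
\end{Def}

Approximability does not depend on $S$. It may be checked on a
finite-index subgroup $H_0$, since we can extend $f$ by
$f(ht)=f(h)\rho(t)$, where $h\in H_0$ and $t$ runs over coset
representatives.

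Write $G=K\exp(\fa^+)K$ for a Cartan decomposition and $\kappa\colon
G\to\fa^+$ for the Cartan projection. Multiplication on either side by
elements of a compact set changes $\kappa$ by a bounded amount. Roots
will always be restricted roots. A representation $\rho$ is
\textsl{Anosov} if there is $c_0>0$ with
$\beta(\kappa(\rho(h)))\geq c_0|h|-1/c_0$ for all $h$ and all simple
roots $\beta$; this agrees with the usual definition by~\cite{KLP2}.
Its projection to each simple factor is then discrete and faithful.

\begin{Prop}[Kapovich--Leeb--Porti]
\label{prop:morse}
Let $\rho$ be Anosov. There are $\ep_0,c_0>0$ and a compact set
$\Omega\subset G$ with the following property. If $f$ is an
$\ep_0$--perturbation of $\rho$ and $h_0,\ldots,h_n$ is a geodesic in
the Cayley graph of $H$, then there are $y\in G$ and
$Y_0,\ldots,Y_n\in\fa$ such that
\[ f(h_j)\in y\exp(Y_j)\,\Omega, \qquad
   \beta(Y_k-Y_j)\geq c_0(k-j)-1/c_0 \]
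for all $j\leq k$ and all simple roots $\beta$.
\end{Prop}

\begin{proof}
By~\cite{KLP1}, the orbit map of $\rho$ in $G/K$ sends geodesics to
uniform Morse quasigeodesics. Given a radius, we can take $\ep_0$ so
small that on each ball of that radius $f$ lies within distance one of
a left translate of $\rho$. By the local-to-global principle
of~\cite[Section 7]{KLP1}, $f$ also sends geodesics to uniform Morse
quasigeodesics. Such a path stays near a diamond in a maximal flat,
and the conclusion is the Morse property written in coordinates on
that flat.
\end{proof}

In particular, all representations near $\rho$ are Anosov.

\begin{Lem}
\label{lem:dense}
Let $\rho$ be Anosov and Zariski dense. For small $\ep$, the holonomy
of every $\Gamma$--periodic $\ep$--perturbation of $\rho$ is Anosov
and Zariski dense.
\end{Lem}

\begin{proof}
For $h\in H'$ we have $f(1)^{-1}\theta(h)f(1)=f(1)^{-1}f(h)$, so
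$\theta$ is Anosov by Proposition~\ref{prop:morse}.

Suppose that $f_n$ are $\ep_n$--perturbations with $\ep_n\to0$, whose
holonomies $\theta_n\colon H_n\to\Gamma$ are not Zariski dense. Let
$\fl_n\neq\fg$ be the Lie algebra of the Zariski closure of
$\theta_n(H_n)$. We may assume that its dimension is constant. The map
$h\mapsto\Ad(f_n(h))^{-1}\fl_n$ factors through the finite set
$H_n\backslash H$, and pushes the uniform measure to a probability
measure on a Grassmannian of $\fg$. Any weak limit of these measures
is $\rho(H)$--invariant. Stabilizers of probability measures on real
projective spaces are algebraic, so the limit is $G$--invariant. As
$G$ has no compact factors, it is supported on fixed points of $G$
(see~\cite[Section 3.2]{Zimmer} for both facts). Hence conjugates of
the $\fl_n$ accumulate on a proper ideal $\mathfrak{i}$.

A subalgebra near $\mathfrak{i}$ is the graph of a small homomorphism
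$\psi$ from $\mathfrak{i}$ to the complementary ideal. Since
$\mathfrak{i}=[\mathfrak{i},\mathfrak{i}]$, we have $\|\psi\|\leq
C\|\psi\|^2$, and so $\psi=0$. Thus $\fl_n=\mathfrak{i}$ for
infinitely many $n$. Then $\theta_n$ has finite image in some simple
factor, which is impossible for an Anosov representation.
\end{proof}

\begin{Def}
\label{def:sparse}
Consider a simple factor of $G$ of rank at least two, with highest
root $\alpha$. We say that $\rho$ is \textsl{sparse} in this factor
if, for some $0<s_0<1/2$, the function
$\Xi(y)=\exp(-s_0\,\alpha(\kappa(y)))$ satisfies $\sum_{h\in
H}\Xi(\rho(h))<\infty$.
\end{Def}

Sparseness is an open condition on Anosov representations. Indeed, put
$s_n=\sum_{|h|=n}\Xi(\rho(h))$. By Proposition~\ref{prop:morse},
$\kappa\circ\rho$ is additive along geodesics up to a bounded error,
so $s_{n+n'}\leq Cs_ns_{n'}$ with $C$ locally uniform in $\rho$. The
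series therefore converges exactly when $Cs_n<1$ for some $n\geq1$.

\begin{Prop}
\label{prop:model}
If $\Sigma$ has large enough genus, there is a Zariski dense Anosov
representation $H\to G$ which is sparse in every simple factor of rank
at least two.
\end{Prop}

\begin{proof}
We use the familiar bending construction. For each simple root $\beta$
choose $E_\beta\in\fg_\beta$ and $F_\beta\in\fg_{-\beta}$ whose
bracket is the coroot $\beta^\vee$. Let $Y=\sum n_\beta\beta^\vee$ be
the element with $\beta(Y)=2$ for all simple $\beta$. A difference of
simple roots is not a root, so $Y$, $\sum E_\beta$, $\sum n_\beta
F_\beta$ is an $\mathfrak{sl}_2$--triple. Its weights on $\fg$ are
even. It therefore defines $\iota\colon\PSL_2(\R)\to G$, and $\fg$ is
generated as a $\PSL_2(\R)$--module by the centralizer $\fg_0$ of $Y$.

Realize $H$ as a Fuchsian group of genus $n\geq\dim\fg_0+2$, with
standard generators $a_i,b_i$. Let $\ell(h)$ be the distance by which
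$h$ moves a basepoint of $\mathbb{H}^2$. Then
$\kappa(\iota(h))=\ell(h)Y/2+O(1)$, so $\iota|_H$ is Anosov. In a
factor whose highest root has height $m$, the series of
Definition~\ref{def:sparse} is comparable with $\sum
e^{-s_0m\ell(h)}$, which converges when $s_0m>1$. In rank at least two
we have $m\geq3$, except for the root system $A_2$.

Choose $V_2,\ldots,V_n$ spanning $\fg_0$. We take $V_2\in\fa$ to be
linearly independent of $Y$ in each factor of type $A_2$, and zero in
the other factors. Choose $k_i$ in the image of $\iota$ with
$\iota(a_i)\in k_i\exp(\R Y)k_i^{-1}$. Define $\rho^t$ by
\[ \rho^t(b_i)=\iota(b_i)\,k_i\exp(t_iV_i)k_i^{-1}\qquad(i\geq2), \]
keeping the other generators fixed. No commutator $[a_i,b_i]$ changes,
so $\rho^t$ is a representation. It is Anosov for small $t$.

First take $t_2\neq0$ and the other $t_i$ zero. In a factor of type
$A_2$, the $E_\beta$ and $F_\beta$ generate a copy of
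$\mathfrak{sl}_3(\R)$ with the same Cartan subspace and roots. There
$\rho^t$ is a small deformation in $\SL_3(\R)$ of a lattice of
$\SO(2,1)$, and it preserves no conic. It acts cocompactly on a
strictly convex domain which is not an ellipse~\cite{CG}, and
displacement in the Hilbert metric is $\frac12\alpha\circ\kappa+O(1)$.
By Crampon's theorem~\cite{Crampon}, the exponential growth rate of
such an action is less than one. Hence $\rho^t$ is sparse in all the
required factors, and remains so under a small change of $t$.

The Zariski closure of a one-parameter group has only countably many
algebraic subgroups. So, for $t_i$ outside a countable set, the
Zariski closure of $\langle\exp(t_iV_i)\rangle$ contains $\exp(\R
V_i)$. Choose every $t_i$ in this way. The Zariski closure of
$\rho^t(H)$ contains the image of $\iota$, because $a_1$ and $b_1$
were not moved. It then contains each $\exp(\R V_i)$. Its Lie algebra
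is a $\PSL_2(\R)$--module containing $\fg_0$, and so equals $\fg$.
\end{proof}

From now on $\rho$ is any Zariski dense Anosov representation.

\begin{Lem}
\label{lem:family}
After passing to a finite-index subgroup, we may obtain $\Sigma$ from
a polygon $\Delta$ with boundary word
\[ r\;=\;b\,a\,c\,d\;b^{-1}a^{-1}c^{-1}d^{-1}\,
   \prod_i[p_i,q_i]\,\prod_j[u_j,v_j] \]
in such a way that the following hold.
\begin{enumerate}
\item The subgroup $D$ generated by the $p_i$ and $q_i$ has Zariski
dense image under $\rho$.
\item There is a continuous family of representations $\rho_g$,
indexed by $g$ in a neighbourhood of $\rho(a)$ in $G$, with
$\rho_{\rho(a)}=\rho$ and $\rho_g(a)=g$, such that $\rho_g$ agrees
with $\rho$ on $b$, $c$, $d$ and $D$.
\end{enumerate}
\end{Lem}

\begin{proof}
Pass to a cover of genus greater than $\dim G$, and take standard
generators, two for each handle. For a non-empty set $J$ of handles,
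let $\fl(J)$ be the Lie algebra of the Zariski closure of the image of
the subgroup they generate. It projects non-trivially to each simple
factor. If $\fl(J)\neq\fg$, it is therefore not an ideal, so some
generator fails to normalize it. Adding the handle of that generator
increases $\dim\fl(J)$. Thus $\fl(J)=\fg$ for some $J$ which omits a
handle.

The handles in $J$ span a subsurface with one boundary component. It
has four disjoint lifts to a four-fold cyclic cover defined by the
omitted handle. Use one lift for the $p_i,q_i$ and another for some of
the $u_j,v_j$. The rest of the cover has genus at least two, and
supplies $a,b,c,d$ and the remaining $u_j,v_j$. Here we use the fact
that identifying opposite sides of an octagon gives a surface of genus
two with one vertex.

The map $\prod_j[u_j,v_j]$, from a power of $G$ to $G$, is a
submersion at every tuple with discrete
centralizer~\cite[Section 3.7]{Goldman}. The implicit function theorem
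now lets us compensate for a change in $\rho(a)$ by changing only the
images of the $u_j$ and $v_j$.
\end{proof}

We let $S$ be this generating set. A \textsl{positive word} will mean
a non-empty word in the $p_i$ and $q_i$ without inverses.

\begin{Lem}
\label{lem:return}
Suppose $\Gamma$ is cocompact or irreducible. There is a relatively
compact open set $X_0\subset X$ such that every $x\in X$ has
$x\rho(k)\in X_0$ for some positive word $k$. The length of $k$ can be
bounded as $x$ ranges over any compact set.
\end{Lem}

\begin{proof}
If $X$ is compact, take $X_0=X$. Otherwise, consider a finitely
supported random walk on $G$ whose support generates a Zariski dense
subgroup. Eskin--Margulis~\cite[Section 2]{EM} proved that there is a
compact subset of $X$ which, from every starting point, is occupied
with probability at least $1/2$ at all sufficiently late times. Apply
this to the $\rho(p_i)$ and $\rho(q_i)$, and let $X_0$ be a
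neighbourhood of that set. The bound on lengths follows because $X_0$
is open.
\end{proof}

We assume that $\Gamma$ is cocompact or irreducible until
Corollary~\ref{cor:reducible}.

\section{Removing branch points}
\label{sec:branch}

For each $s\in S$ the polygon $\Delta$ has two $s$--sides, which we
call left and right according to the side of the loop $s\subset\Sigma$
on which the polygon lies. An oriented side carries a letter in
$S^{\pm1}$.

\begin{Def}
A \textsl{system of labels} is a set divided into three parts.
\begin{enumerate}
\item A finite set $T$ of \textsl{periodic} labels, with a permutation
$\sigma$ of $T$ and elements $\gamma_\tau\in\Gamma$ for $\tau\in T$.
These labels have depth zero.
\item A finite set of \textsl{guided} labels. Each guided label
$\lambda$ has a positive integer depth, a letter $s_\lambda\in
S^{\pm1}$, an element $\gamma_\lambda\in\Gamma$, and a successor
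$\lambda^+$, which is a periodic or guided label of smaller depth.
\item A set of \textsl{remote} labels.
\end{enumerate}
\end{Def}

Suppose a copy of $\Delta$ has a label at each corner and an element
of $\Gamma$ on each oriented side, inverted when the orientation is
reversed. The \textsl{type} of an oriented side is the list
$(s,\lambda,\gamma,\lambda')$ of its letter, initial label, element
and final label. Unless we say otherwise, a side is oriented so that
its letter lies in $S$.

\begin{Def}
Such a copy of $\Delta$ is a \textsl{labelled polygon} if:
\begin{enumerate}
\item[(L1)] the product of the elements round its boundary is trivial;
\item[(L2)] every $a$--side with a periodic label at either end has
type $(a,\tau,\gamma_\tau,\sigma\tau)$ for some $\tau\in T$;
\item[(L3)] every oriented side which starts at a guided label
$\lambda$ and carries the letter $s_\lambda$ has type
$(s_\lambda,\lambda,\gamma_\lambda,\lambda^+)$.
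\end{enumerate}
An \textsl{assembly} is a closed surface, possibly disconnected, made
from a finite non-empty collection of labelled polygons by gluing each
left side to a right side of the same type.
\end{Def}

An assembly covers $\Sigma$, with branching only at its vertices. The
\textsl{degree} of a vertex is the local degree of this map.

\begin{Prop}
\label{prop:unbranch}
Suppose that in some assembly every remote vertex has degree one. Then
there is an assembly, made from copies of the same labelled polygons,
in which every vertex has degree one.
\end{Prop}

\begin{proof}
Among the guided vertices of degree greater than one, choose $v$ of
greatest depth. Let its label be $\lambda$ and its degree $k$. Exactly
$k$ edges with letter $s_\lambda$ leave $v$; call them
$E_1,\ldots,E_k$ in cyclic order. By (L3) they have the same type, and
they end at vertices labelled $\lambda^+\neq\lambda$. They divide a
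neighbourhood of $v$ into $k$ sectors, the $i$th running from one side
of $E_i$ to the opposite side of $E_{i+1}$.

Cut along these edges, and glue together the two sides bounding each
sector. The result is an assembly in which $v$ has become $k$ vertices
of degree one. The only other vertices affected are labelled
$\lambda^+$, and have smaller depth. After finitely many such steps,
all vertices of degree greater than one are periodic.

Now cut along every $a$--edge with periodic endpoints. By (L2), this
includes every $a$--edge at every periodic vertex. The loop $a$
divides a neighbourhood of the vertex of $\Sigma$ into a left and a
right half-disc, and each periodic vertex falls apart into copies of
these half-discs. So we obtain a compact surface without branching.
Each of its boundary circles consists entirely of left $a$--sides or
entirely of right $a$--sides, and its labels run round an orbit of
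$\sigma$. For each $\tau$, equally many left and right boundary sides
start at $\tau$.

Let $N$ be a common multiple of the lengths of the boundary circles.
Pull back the cover of $\Sigma$ defined by the homomorphism $H\to\Z/N$
which sends $a$ to $1$ and the other generators to $0$. Every boundary
circle now has length exactly $N$. Counting sides, we see that each
orbit of $\sigma$ occurs on equally many left and right circles. Glue
these in pairs, matching the labels. Each periodic vertex is then made
of one left and one right half-disc, so it has degree one.
\end{proof}

\section{The set of periodic labels $T$}
\label{sec:periodic}

Fix $\ep>0$. Choose a small open ball $U$ about $\rho(a)$, whose
closure lies in the domain of the family $\rho_g$, and then a small
ball $B$ about the identity, so that
\begin{equation}
\label{eq:small}
B\rho(a)B\subset U, \qquad
\dist(y,\rho(s))<\ep \quad\text{for } y\in B\rho_g(s)B,\ g\in U,\ s\in S.
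\end{equation}
Let $\nu$ be Haar measure on $U$, scaled to have total mass one.

Using a fine triangulation, partition $X$ into a locally finite family
of Borel \textsl{cells} of positive measure. We require each cell $C$
to be the injective image of a Borel set $\widetilde C\subset G$ with
$\widetilde C^{-1}\widetilde C\subset B$. Write $C(x)$ for the cell of
$x$, and $\tilde x$ for its lift to $\widetilde{C(x)}$. The equation
\[ \tilde x\,y=\gamma(x,y)\,\widetilde{xy} \qquad (x\in X,\ y\in G) \]
defines $\gamma(x,y)\in\Gamma$, and
$\gamma(x,yy')=\gamma(x,y)\gamma(xy,y')$. The \textsl{code} of $(x,y)$
is the triple $(C,\gamma,C')=(C(x),\gamma(x,y),C(xy))$, which we
regard as an arrow from $C$ to $C'$. It satisfies
\begin{equation}
\label{eq:code}
\widetilde C^{-1}\gamma\,\widetilde C'\subset ByB.
\end{equation}

Call a code $e=(C,\gamma,C')$ \textsl{full} if $\widetilde
C^{-1}\gamma\widetilde C'\subset U$. In this case the map
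$(x,g)\mapsto(\tilde x,\gamma^{-1}\tilde xg)$ identifies the pairs in
$X\times U$ having code $e$ with the whole of $\widetilde
C\times\widetilde C'$, and it preserves Haar measure. Thus, if $(x,g)$
has law $\mu\times\nu$, the code $e$ occurs with probability
\[ m_e=\mu(C)\mu(C')/\vol(U). \]
Given that it occurs, $x$ is uniform in $C$ and $xg$ is uniform in
$C'$.

\begin{Lem}
Every cell lies on a finite directed cycle of full codes.
\end{Lem}

\begin{proof}
The code of $(x,\rho(a))$ is full for every $x$, by~\eqref{eq:small}
and~\eqref{eq:code}. Weight each code by the measure of the set of $x$
giving it, and discard those of weight zero. The total weight is
finite, and the weights entering and leaving a cell $C$ both add up to
$\mu(C)$. Choose an arrow from $C$ to some $C'$. No weight leaves the
set of cells reachable from $C'$, so none enters it. Hence $C$ belongs
to this set.
\end{proof}

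Choose finitely many such cycles which together visit every cell
meeting $X_0$. Let $T$ be the disjoint union of their sets of
positions, let $\sigma$ advance each position by one step, and let
$e_\tau=(C_\tau,\gamma_\tau,C_{\sigma\tau})$ be the code leaving
position $\tau$. Put $X_T=\bigcup_\tau C_\tau$.

Choose $\eta>0$ with $|T|\eta<m_{e_\tau}$ for all $\tau$, and note
that $m_{e_\tau}\leq\mu(C_\tau)$. Choose half-open intervals
$I_\tau\subset\R/\Z$ of length $\eta/\mu(C_\tau)$, placing those which
belong to the same cell consecutively, starting at $0$. Set
\[ W=X\times\R/\Z, \qquad W_\tau=C_\tau\times I_\tau, \qquad
   W_T=\bigcup_\tau W_\tau. \]
The sets $W_\tau$ are disjoint, and $X_0\times[0,1/n_0)\subset W_T$
for some integer $n_0\geq1$. We give $W$ the product probability
measure.

\begin{Lem}
\label{lem:coupling}
There is a rule which assigns to each $(x,g)\in X\times U$ a random
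pair $t,t'\in\R/\Z$, with the following properties. Write $w=(x,t)$
and $w'=(xg,t')$.
\begin{enumerate}
\item Either neither of $w,w'$ lies in $W_T$, or there is $\tau$ such
that $w\in W_\tau$, $w'\in W_{\sigma\tau}$ and $(x,g)$ has code
$e_\tau$.
\item If $(x,g)$ has law $\mu\times\nu$, then each of $w$ and $w'$ is
uniform in $W$.
\item If neither $x$ nor $xg$ lies in $X_T$, then $t$ and $t'$ are
independent and uniform.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $e$ be the code of $(x,g)$. Select at most one $\tau$, giving
probability $\eta/m_e$ to each $\tau$ with $e_\tau=e$. If $\tau$ is
selected, take $t$ uniform in $I_\tau$ and $t'$ uniform in
$I_{\sigma\tau}$. Otherwise take $t$ and $t'$ independent and uniform
subject to $w,w'\notin W_T$. Properties (1) and (3) are clear.

Under $\mu\times\nu$, each $\tau$ is selected with probability $\eta$,
and then $x$ is uniform in $C_\tau$. So the probability of selecting
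$\tau$, given $x\in C_\tau$, is $\eta/\mu(C_\tau)$. This is the length
of $I_\tau$, and it follows that $t$ is uniform given $x$. In the same
way, the probability of selecting $\tau$ given $xg\in C_{\sigma\tau}$
is the length of $I_{\sigma\tau}$. This proves (2).
\end{proof}

\section{Balancing left and right sides}
\label{sec:balance}

The universal cover $\widetilde\Sigma$ is tiled by copies of $\Delta$,
called faces, and its 1--skeleton is the Cayley graph of $H$. When we
speak of \textsl{components} of a subset of $H$, two vertices count as
adjacent if they lie on a common face.

\begin{Def}
The family $\rho_g$ has \textsl{finite excursions} if there is a
compact set $X_*\subset X$ such that, for every $g$ near $\rho(a)$ and
almost every $x\in X$, all components of $\{h\in H: x\rho_g(h)\notin
X_*\}$ are finite.
\end{Def}

\begin{Prop}
\label{prop:closing}
If the family $\rho_g$ has finite excursions, then $\rho$ is
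approximable in $\Gamma$.
\end{Prop}

\begin{proof}
Carry out the construction of Section~\ref{sec:periodic}, with $U$ so
small that the hypothesis applies to every $g\in U$.

\medskip\noindent\textbf{The labels.}
Let $D'=\langle d,D\rangle$. Define $\chi\colon H\to\R/\Z$ by sending
$d$ to $1/n_0$ and the other generators to $0$. Then $D'$ acts on $W$
by
\[ (x,t)\cdot k=(x\rho(k),\,t+\chi(k)). \]
The \textsl{depth} of $w\in W$ is the least length of a word in
$d,p_i,q_i$ and their inverses which carries $w$ into $W_T$. We can
move $t$ into $[0,1/n_0)$ by a power of $d$ less than $n_0$, and then
move $x$ into $X_0$ by Lemma~\ref{lem:return} without changing $t$. So
depth is finite, and bounded on compact sets. Conversely, a set of
bounded depth is relatively compact. For $w$ of positive depth, let
$s(w)$ be the first of these letters, in some fixed order, which
lowers its depth.

Choose $R$ so that $(x,t)$ has depth at most $R$ whenever $x\in X_*$,
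and whenever $x\in X_T\,\rho_g(k)$ with $g\in U$ and $|k|$ at most the
length of $r$. Define the label $\lambda(w)$ of $w=(x,t)$ as follows.
\begin{itemize}
\item If $w\in W_\tau$, it is the periodic label $\tau$.
\item If $w$ has depth between $1$ and $R$, it is the guided label
\[ \bigl(C(x),\ s(w),\ \gamma(x,\rho(s(w))),\ \lambda(w\cdot s(w))\bigr), \]
whose last three entries serve as $s_\lambda$, $\gamma_\lambda$ and
$\lambda^+$.
\item If $w$ has depth greater than $R$, it is the remote label $C(x)$.
\end{itemize}
Every label determines a cell. There are finitely many guided labels,
since the cells are locally finite and $\Gamma$ is discrete.

\medskip\noindent\textbf{A random plane.}
Choose $(x,g)$ with law $\mu\times\nu$, and put $x_h=x\rho_g(h)$.
Independently of this, choose $t_h\in\R/\Z$ uniformly and
independently at one point of each coset $hD'$, and extend by
$t_{hk}=t_h+\chi(k)$ for $k\in D'$. Give the vertex $h$ the label
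$\lambda(x_h,t_h)$, and give the edge from $h$ to $hs$ the element
$\gamma(x_h,\rho_g(s))$. The law of this labelling of
$\widetilde\Sigma$ is invariant under deck transformations. Every face
satisfies (L1) because $\rho_g$ is a representation, and (L3) because
$\rho_g=\rho$ on $D'$. A face none of whose points $x_h$ lies in $X_T$
satisfies (L2) vacuously.

Call a side or an edge \textsl{free} if neither of its labels is
remote. Only finitely many types of free side can occur. For a face
$F$, let $\pa F$ be the sum of the types of its free left sides minus
the sum of the types of its free right sides, in the real vector space
with these types as basis. Fix a face $F_0$. Its two $s$--sides differ
by a deck transformation, so their types have the same law. Hence
$\E\,\pa F_0=0$.

\medskip\noindent\textbf{Enforcing (L2).}
Let $A$ be the event that $x_h\in X_T$ for some corner $h$ of $F_0$.
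Off $A$, put $F_0'=F_0$. On $A$, form $F_0'$ by discarding the values
of $t$ at the ends of the two $a$--sides, choosing them afresh for
each of these sides by Lemma~\ref{lem:coupling}, and relabelling these
four corners. Then $F_0'$ satisfies (L2) by
Lemma~\ref{lem:coupling}(1). It still satisfies (L1) and (L3), since
the elements of $\Gamma$ are unchanged and only $a$--, $b$-- and
$c$--sides meet the altered corners. We claim that
\begin{equation}
\label{eq:mean}
\E\,\pa F_0'=0.
\end{equation}

Looking at homology shows that $a,b,c\notin D'$. So, given $(x,g)$,
the original values of $t$ at the two ends of an $a$--, $b$-- or
$c$--side are independent and uniform. By
Lemma~\ref{lem:coupling}(3), each $a$--side of $F_0'$ therefore
follows the rule of that lemma off $A$ as well as on $A$. Thus the
types of the two $a$--sides have the same law.

By the form of $r$, each $b$--side has exactly one end $h$ on an
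$a$--side. The point $(x_h,t_h)$ of $F_0'$ is uniform in $W$ by
Lemma~\ref{lem:coupling}(2). The value of $t$ at the other end is
uniform and independent of this point. Since $\rho_g(b)=\rho(b)$ does
not depend on $g$, these data determine the type of the side. Its law
is therefore the same in $F_0'$ as in $F_0$. The same argument applies
to the $c$--sides, and the remaining sides are untouched. This
proves~\eqref{eq:mean}.

\medskip\noindent\textbf{A finite solution.}
In the random plane, link two faces when they share a remote vertex,
and call the resulting equivalence classes \textsl{clusters}. A remote
vertex $h$ has $x_h\notin X_*$, so by hypothesis and Fubini's theorem
all clusters are almost surely finite. Let $Q$ be the cluster of
$F_0$, and put $\pa Q=\sum_{F\in Q}\pa F$. Translating the $h$th term
by $h^{-1}$ gives the mass transport identity
\[ \E\,\frac{\pa Q}{|Q|}
 =\sum_{h\in H}\E\,\frac{1_{hF_0\in Q}\;\pa(hF_0)}{|Q|}
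 =\sum_{h\in H}\E\,\frac{1_{h^{-1}F_0\in Q}\;\pa F_0}{|Q|}
 =\E\,\pa F_0. \]
On $A$, neither $F_0$ nor $F_0'$ has a remote corner, by the choice of
$R$. In particular $Q=\{F_0\}$. Put $Q'=\{F_0'\}$ on $A$ and $Q'=Q$
off $A$. All members of $Q'$ are labelled polygons, since a face in a
cluster with more than one member has no point $x_h$ in $X_T$.
Moreover
\[ \E\,\frac{\pa Q'}{|Q'|}
  =\E\,\frac{\pa Q}{|Q|}+\E\,\pa F_0'-\E\,\pa F_0=0. \]

In finite dimensions, the mean of a bounded random vector lies in the
convex hull of any set which almost surely contains it. (Otherwise a
separating hyperplane through the mean almost surely contains the
vector, and we may induct on dimension.) Our vectors are rational. So
there is a finite non-empty list $Q_1,\ldots,Q_k$ of values of $Q'$,
with repetitions allowed, such that $\sum\pa Q_i=0$.

The two faces along an edge which is not free belong to the same
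cluster. Glue the polygons of each $Q_i$ along such edges as they were
glued in the plane. Each remote vertex is then completely surrounded,
and has degree one. The sides still unglued are the free ones, and the
equation $\sum\pa Q_i=0$ lets us pair them by type. We obtain an
assembly to which Proposition~\ref{prop:unbranch} applies.

\medskip\noindent\textbf{The perturbation.}
A component of the resulting assembly is a finite cover
$H'\backslash\widetilde\Sigma$ of $\Sigma$. Lift its labels and
elements to $\widetilde\Sigma$. Let $\Theta(h)\in\Gamma$ be the
product of the elements along an edge path from $1$ to $h$, which is
well defined by (L1). Then $\Theta(h'h)=\Theta(h')\Theta(h)$ for
$h'\in H'$. Fix a point $y_C\in\widetilde C$ for each cell, and set
$f(h)=\Theta(h)y_C$, where $C$ is the cell determined by the label of
$h$. This map is $\Gamma$--periodic, with holonomy $\Theta|_{H'}$.
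Finally, $f(h)^{-1}f(hs)=y_C^{-1}\gamma\, y_{C'}$, where
$(C,\gamma,C')$ is the code of some pair $(x,\rho_g(s))$ with $g\in
U$. By~\eqref{eq:small} and~\eqref{eq:code}, $f$ is an
$\ep$--perturbation of $\rho$.
\end{proof}

\section{Proof of main theorem: non-cusped case}
\label{sec:compact}

\begin{Thm}
\label{thm:compact}
Let $\Gamma$ be a cocompact lattice in $G$. Every Zariski dense Anosov
representation $H\to G$ is approximable in $\Gamma$, and $\Gamma$
contains a Zariski dense Anosov surface subgroup.
\end{Thm}

\begin{proof}
Taking $X_*=X$ shows that the family of Lemma~\ref{lem:family} has
finite excursions, so Proposition~\ref{prop:closing} gives the first
assertion. For the second, apply the first to the representation of
Proposition~\ref{prop:model}, and use Lemma~\ref{lem:dense}.
\end{proof}

\section{Proof of main theorem: general case}
\label{sec:general}

\begin{Thm}
\label{thm:general}
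Let $\Gamma$ be a cusped irreducible lattice in $G\neq\PSL_2(\R)$.
Then $\Gamma$ contains a Zariski dense Anosov surface subgroup.
\end{Thm}

As in the non-cusped case, this follows from
Proposition~\ref{prop:model}, Lemma~\ref{lem:dense} and an
approximation theorem.

\begin{Thm}
\label{thm:approx}
Let $\Gamma$ be a cusped irreducible lattice in $G\neq\PSL_2(\R)$, and
let $\rho\colon H\to G$ be Zariski dense and Anosov. If $G$ has a
simple factor of rank at least two, suppose that $\rho$ is sparse in
some such factor. Then $\rho$ is approximable in $\Gamma$.
\end{Thm}

The hypotheses pass to finite-index subgroups of $H$. By
Proposition~\ref{prop:closing}, it remains to show that the family
$\rho_g$ has finite excursions. We keep $g$ in a small compact
neighbourhood of $\rho(a)$, on which Proposition~\ref{prop:morse}
applies to $\rho_g$. There are two cases.

\subsection*{Case A: all factors have rank one}

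Write $G=G_1\times\cdots\times G_m$, and let $o_i$ be a basepoint in
the symmetric space of $G_i$. If $m\geq2$, then $\Gamma$ is arithmetic
by Margulis' theorem~\cite{Margulis}, and has $\mathbb{Q}$--rank one.
For every $m$, reduction theory~\cite{GR,Prasad} provides a countable
$\Gamma$--invariant family of functions
\[ \phi(y)=\sum_i c_i\,B_i(y_io_i) \qquad (y\in G), \]
where $c_i>0$ and $B_i$ is a Busemann function of the $i$th factor,
with two properties. The sets $\{\phi<0\}$ are disjoint, and for each
$L\geq0$ the set where every $\phi$ is at least $-L$ is compact modulo
$\Gamma$. If some factor is $\PSL_2(\R)$, then $m\geq2$ and we may
take $\Gamma$ to be commensurable with $\PSL_2(\mathcal{O}_k)$ for a
number field $k$. In curvature $-1$ we then have $c_i=1$ at the real
places and $c_i=2$ at the complex places.

Choose $L$ greater than the variation of any $\phi(y\rho_g(h))$ as $h$
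runs over the corners of a face, and let $X_*$ be the corresponding
compact set. For $x=\Gamma y$, each component of $\{h:x\rho_g(h)\notin
X_*\}$ is contained in $\{h:\phi(y\rho_g(h))<0\}$ for a single $\phi$.
So it suffices to fix $g$ and $\phi$, and to prove for almost every
$y$ that
\begin{equation}
\label{eq:proper}
\phi(y\rho_g(h))\to+\infty \qquad\text{as } |h|\to\infty.
\end{equation}

The projection $\rho_i$ of $\rho_g$ to $G_i$ is convex cocompact. Let
$\ell_i(h)$ be the distance by which $\rho_i(h)$ moves $o_i$, and let
$\xi_i$ be the centre of the Busemann function $B_i\circ y_i$. If
$G_i\neq\PSL_2(\R)$, the limit set of $\rho_i$ is a proper subset of
the sphere at infinity and has measure zero, so for almost every $y$
it misses $\xi_i$. If $G_i=\PSL_2(\R)$, then $\xi_i$ corresponds to a
point $\zeta_i\in\pa H$. These points are distinct for almost every
$y$.

Let $h_n\to\zeta\in\pa H$. Unless $\zeta=\zeta_i$, we have
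$B_i(y_i\rho_i(h_n)o_i)=\ell_i(h_n)+O(1)$. So we need only consider
the case $\zeta=\zeta_i$. Fix a geodesic ray from $1$ to $\zeta_i$,
let $h_n'$ be a vertex on it nearest to $h_n$, and choose $j\neq i$.
The $i$th Busemann function is at least $-\ell_i(h_n')-O(1)$, and
$\ell_j(h_n)\geq\ell_j(h_n')-O(1)$. It is therefore enough to show
that $c_j\ell_j-\ell_i$ tends to $+\infty$ along the ray.

We first observe that
\begin{equation}
\label{eq:series}
\sum_{h\in H}e^{-(\ell_i(h)+c_j\ell_j(h))/2}<\infty.
\end{equation}
If $j$ is a real place, then $\rho_i$ and $\rho_j$ are not conjugate
in $\mathrm{PGL}_2(\R)$: this holds for $\rho$ by Zariski density, and
is an open condition. In that case~\eqref{eq:series} is a theorem of
Bishop--Steger~\cite{BS}. If $j$ is a complex place, then $c_j=2$ and
the critical exponent $\delta$ of the quasi-Fuchsian group $\rho_j(H)$
is less than $2$. Apply H\"older's inequality with conjugate exponents
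$p>2$ and $q>\delta$.

Now let $y$ be uniform in a bounded open set. The ray can pass through
$h$ only if $\xi_i$ lies in the shadow of a ball of fixed radius about
$\rho_i(h)o_i$, and this has probability $O(e^{-\ell_i(h)})$. For any
constant $L'$, the sum of $e^{-\ell_i(h)}$ over those $h$ with
$c_j\ell_j(h)-\ell_i(h)\leq L'$ is at most $e^{L'/2}$ times the
series~\eqref{eq:series}. By the Borel--Cantelli lemma, the ray almost
surely contains only finitely many such $h$. This
proves~\eqref{eq:proper} and completes Case A.

\subsection*{Case B: some factor has rank at least two}

Our first step reduces the problem from arbitrary paths to geodesics.

\begin{Lem}
\label{lem:barrier}
For every compact $X_1\subset X$ there is a compact $X_*\subset X$
with the following property, for all $x$ and all $g$ near $\rho(a)$.
If $\{h:x\rho_g(h)\notin X_*\}$ has an infinite component, then
$\{h:x\rho_g(h)\notin X_1\}$ contains the vertices of a geodesic ray.
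\end{Lem}

\begin{proof}
Compactify $\widetilde\Sigma$ to a closed disc with boundary $\pa H$.
The group $D$ is the fundamental group of a proper subsurface. It is
quasiconvex and free on the $p_i,q_i$, and its limit set $\Lambda$ is
a proper closed subset of $\pa H$. Every open arc of $\pa H$ contains
a translate of $\Lambda$. The pairs of endpoints of bi-infinite
geodesics through $1$ form a compact set. Hence there is a finite set
$\Phi\subset H$ such that, for any such pair, each of the two
complementary arcs contains $k\Lambda$ for some $k\in\Phi$. Fix an
edge path from $1$ to each $k\in\Phi$.

Suppose $x\rho_g(h)\in X_1$ and $k\in\Phi$. Starting at $h$, follow
the translate of the fixed path to $hk$. Then follow an infinite
sequence of positive words supplied by Lemma~\ref{lem:return}, each
returning the orbit to $X_0$. Call the resulting path a
\textsl{barrier}. It converges to a point of $hk\Lambda$. The positive
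words have bounded length and $\rho_g=\rho$ on $D$, so there is a
compact set $X_2$, independent of $x,g,h,k$, which contains
$x\rho_g(h')$ for every vertex $h'$ of the barrier. Choose a compact
$X_*$ containing $X_2\rho_g(k')$ for all $g$ and all $k'$ no longer
than $r$. Then no face with a corner in $\{h:x\rho_g(h)\notin X_*\}$
meets a barrier.

Consider an infinite component of this set, and let $\mathcal{F}$ be
the union of the faces meeting it. Then $\mathcal{F}$ is connected,
and misses every barrier. Take a geodesic ray $(h_n)$ from a vertex
$h_0$ of the component to a point $\zeta\in\pa H$ at which the
component accumulates.

Suppose that $x\rho_g(h_n)\in X_1$ for infinitely many $n$. Along a
subsequence of these $n$, the translates of the ray by $h_n^{-1}$
converge to a bi-infinite geodesic through $1$, with
$h_n^{-1}h_0\to\zeta^-$ and $h_n^{-1}\zeta\to\zeta^+$. Choose
$k_1,k_2\in\Phi$ with $k_1\Lambda$ and $k_2\Lambda$ in different
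components of $\pa H-\{\zeta^-,\zeta^+\}$. The two corresponding
barriers from $h_n$, translated by $h_n^{-1}$, form a path across the
disc from $k_1\Lambda$ to $k_2\Lambda$. This path lies in a closed set
which is independent of $n$ and misses $\zeta^\pm$. So it separates a
fixed neighbourhood of $\zeta^-$ from a fixed neighbourhood of
$\zeta^+$. For large $n$ the connected set $h_n^{-1}\mathcal{F}$ meets
both neighbourhoods, a contradiction. Thus a tail of $(h_n)$ is the
required ray.
\end{proof}

Let $\Xi$ be the function of Definition~\ref{def:sparse} for a factor
in which $\rho$ is sparse. Let $\pi$ be the representation of $G$ on
$L^2(X)$. Since $\Gamma$ is irreducible, this factor fixes only the
constant functions. We use Oh's uniform bound on matrix
coefficients~\cite{Oh}, for the strongly orthogonal system consisting
of the highest root alone. It gives a constant $C_0$ such that
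\begin{equation}
\label{eq:oh}
|\langle\pi(y)\psi_1,\psi_2\rangle|\leq C_0\,\Xi(y)\,\|\psi_1\|\,\|\psi_2\|
\qquad (y\in G)
\end{equation}
for all $K$--invariant $\psi_1,\psi_2$ of mean zero. The other factors
cause no difficulty, because they act unitarily and commute with the
chosen one.

The next lemma compares an orbit with a random walk. A comparison of
this kind is used to study escape of mass in~\cite{KKLM}.

\begin{Lem}
\label{lem:escape}
There are a constant $C_1$ and a compact set $\Omega_1\subset G$ with
the following property. Let $Z\subset X$ be open, and let
$z_1,\ldots,z_n\in\exp\fa$ satisfy $\beta(\log z_j)\geq1$ for all
simple roots $\beta$. Put $A_j=z_1\cdots z_j$ and $A_0=1$. Then
\[ \mu\{x: xA_j\in Z\text{ for }0\leq j\leq n\}\;\leq\;
   \prod_{j=1}^n C_1\bigl(\mu(Z\Omega_1)+\Xi(z_j)\bigr). \]
\end{Lem}

\begin{proof}
Let $P$ be the minimal parabolic subgroup defined by the positive
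roots, and $N^-$ the opposite unipotent subgroup. Choose compact
neighbourhoods $P_1$ and $N_1$ of the identity in these groups, with
$z^{-1}P_1z\subset P_1$ for all $z\in\exp\fa^+$. The set $N_1P_1$ has
positive Haar measure. Choose a compact set $O=KOK$ containing
$P_1^{-1}N_1P_1$, and let $\omega_0,\ldots,\omega_{n-1}$ be
independent and uniform in $O$.

Put $m_0=1$. Call step $j$ successful if $m_j\omega_j=n_jm_j'$ with
$n_j\in N_1$ and $m_j'\in P_1$, and in that case put
$m_{j+1}=z_{j+1}^{-1}m_j'z_{j+1}\in P_1$. All steps succeed with
probability $q^n$, where $q=\vol(N_1P_1)/\vol(O)$. When they do,
induction gives
\[ \omega_0z_1\cdots\omega_{j-1}z_j=w_jA_jm_j, \qquad
   w_j=\prod_{0\leq i<j}A_in_iA_i^{-1}. \]
Also $w_jA_j=w_nA_jr_j^{-1}$, where
\[ r_j=\prod_{j\leq i<n}(A_j^{-1}A_i)\,n_i\,(A_j^{-1}A_i)^{-1}. \]
The $i$th factor of $r_j$ is at distance $O(e^{-(i-j)})$ from the
identity. Hence $r_j^{-1}m_j$ lies in a fixed compact set $\Omega_1$,
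which we take to satisfy $\Omega_1K=\Omega_1$. Thus
$\omega_0z_1\cdots\omega_{j-1}z_j\in w_nA_j\Omega_1$ for $0\leq j\leq
n$.

Let $E$ be the set in the statement, put $Z'=Z\Omega_1$, and choose
$x$ with law $\mu$, independently of the $\omega_j$. If all steps
succeed and $xw_n\in E$, then $x\omega_0z_1\cdots\omega_{j-1}z_j\in
Z'$ for every $j$. Since $w_n$ does not depend on $x$, we obtain
\[ q^n\mu(E)\leq\langle T_1\cdots T_n1_{Z'},1_{Z'}\rangle, \qquad
   (T_j\psi)(x)=1_{Z'}(x)\,\E\,\psi(x\omega_0z_j). \]
Each $T_j$ preserves the space of $K$--invariant functions supported
on $Z'$. For $\psi_1,\psi_2$ in this space, $\langle
T_j\psi_1,\psi_2\rangle=\langle\pi(z_j)\psi_1,\psi_2'\rangle$, where
$\psi_2'=\E\,\pi(\omega_0^{-1})\psi_2$ is $K$--invariant, has the same
mean as $\psi_2$, and has no larger norm. By Cauchy--Schwarz, the
product of the two means has modulus at most
$\mu(Z')\|\psi_1\|\|\psi_2\|$. Together with~\eqref{eq:oh}, this shows
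that $T_j$ has norm at most $\mu(Z')+C_0\Xi(z_j)$ on this space. The
lemma follows.
\end{proof}

We can now finish Case B. Let $L$ be a large integer and $X_1\subset
X$ a compact set. Consider a geodesic $1=h_0,\ldots,h_{nL}$, with
blocks $k_j=h_{(j-1)L}^{-1}h_{jL}$. Apply Proposition~\ref{prop:morse}
to $\rho_g$, and put $z_j=\exp(Y_{jL}-Y_{(j-1)L})$. For large $L$
these elements satisfy the hypothesis of Lemma~\ref{lem:escape}. Since
$z_j\in\Omega\rho_g(k_j)\Omega^{-1}$, the ratio
$\Xi(z_j)/\Xi(\rho_g(k_j))$ is bounded. If $x\rho_g(h_{jL})\notin
X_1$, then $xy\exp(Y_0)A_j$ lies in $Z=(X-X_1)\Omega^{-1}$. Therefore
\[ \mu\{x:x\rho_g(h_{jL})\notin X_1\text{ for }0\leq j\leq n\}\leq
   \prod_{j=1}^nC_2\bigl(\mu(Z\Omega_1)+\Xi(\rho_g(k_j))\bigr), \]
where $C_2$ is independent of $L$, $X_1$, $g$ and the geodesic.

The set on the left depends only on the blocks. Summing over them, we
find that the set of $x$ for which some geodesic of length $nL$ from
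$1$ has $x\rho_g(h_j)\notin X_1$ throughout has measure at most
\[ \Bigl(C_2\sum_{|k|=L}\bigl(\mu(Z\Omega_1)+\Xi(\rho_g(k))\bigr)\Bigr)^n. \]
By sparseness, we can fix $L$ with
$C_2\sum_{|k|=L}\Xi(\rho_g(k))<1/4$ for $g=\rho(a)$, and hence for all
nearby $g$. As $X_1$ exhausts $X$, the measure of $Z\Omega_1$ tends to
zero. So we can then fix $X_1$ to make the displayed bound at most
$2^{-n}$.

It follows that, for almost every $x$, the set $\{h:x\rho_g(h)\notin
X_1\}$ contains no geodesic ray starting at $1$. Since $\mu$ is
invariant and $H$ is countable, for almost every $x$ it contains no
geodesic ray at all. By Lemma~\ref{lem:barrier}, the family $\rho_g$
has finite excursions. This proves Theorem~\ref{thm:approx}, and with
it Theorem~\ref{thm:general}.\qed

\medskip
We end with two consequences. Any lattice in $G$ has a finite-index
subgroup which is a direct product of irreducible lattices.

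\begin{Cor}
\label{cor:reducible}
A lattice in $G$ contains a surface subgroup if and only if at least
one of its irreducible factors is not virtually free. It contains a
Zariski dense Anosov surface subgroup if and only if none of them is
virtually free.
\end{Cor}

\begin{proof}
Finitely many non-trivial normal subgroups of a surface group have
non-trivial intersection. So a surface group in a direct product
embeds in some factor, while an Anosov one embeds in every factor.
This gives necessity in both statements, and
Theorem~\ref{main:subgroup} gives sufficiency in the first. For the
second, take $\rho$ from Proposition~\ref{prop:model} and apply
Theorem~\ref{main:approx} in each irreducible factor. The resulting
maps together form a $\Gamma$--periodic perturbation of $\rho$, to
which Lemma~\ref{lem:dense} applies.
\end{proof}

The second consequence returns to 3--manifolds. It answers a question
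raised in~\cite{Bowen}; the cocompact case is due to Rao~\cite{Rao}.

\begin{Cor}
For any lattice $\Gamma$ in $\PSL_2(\C)$, the Hausdorff dimensions of
the limit sets of its quasi-Fuchsian surface subgroups are dense in
$[1,2]$.
\end{Cor}

\begin{proof}
The dimensions of quasi-Fuchsian surface groups in $\PSL_2(\C)$ are
dense in $[1,2]$ (see~\cite{Rao}), and those of dimension greater than
one are Zariski dense over $\R$. These are approximable in $\Gamma$ by
Theorem~\ref{main:approx}. By~\cite[Theorem 1.3]{Bowen}, the dimension
for the holonomy of a periodic $\ep$--perturbation tends to the
original dimension as $\ep\to0$.
\end{proof}

\end{document}
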